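# Minimax Rates for Locally Private Linear Regression with Any Number of Rounds of Interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider linear regression under local differential privacy when the covariance of the design is unknown and the analyst may consult the data holders only $r$ times. Let $p$ be the number of covariates, $n$ the sample size, $\varepsilon\le1$ the privacy level, and $N=n\varepsilon^2$. For well-conditioned Gaussian models and every fixed $r$, we show that the minimax squared error is of order $\min\{1,\ p^2/N+(p^3/N)^r\}$. The bounds also determine, up to a constant factor, the number of rounds needed to reach the rate $p^2/N$.

The estimator treats private reports as measurements with error and corrects them through orthogonal scores, whose remainder is a product of two estimation errors. The lower bound shows that no protocol can gain more than one factor of this product per round.

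For $s$-sparse coefficients with $s\ge2$, we show that the rate without interaction is $\min\{1,\ sp^2\log(ep/s)/N\}$. This closes a gap of order $p$ between earlier bounds.

**Keywords:** local differential privacy, interaction, orthogonal scores, error-in-variables, minimax rates.

## 1. Introduction

Under local differential privacy each individual randomizes her own record before releasing it [16, 10]. Accurate procedures in this model are usually interactive: the analyst publishes an estimate, collects reports that depend on it, and repeats. Since each round is slow and costly, Smith, Thakurta and Upadhyay [19] asked how much interaction is needed to minimize a convex risk. Their lower bounds apply to a restricted class of algorithms.

We study this question for least squares with a random design of unknown covariance. In high dimensions even the case of one round has been unresolved. Write $N=n\varepsilon^2$. For $s$-sparse coefficients and subgaussian data, Zhu, Ding, Aggarwal, Xu and Wang [24], extending [21], obtained lower and upper bounds on the squared error whose orders, up to logarithms, are

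$$
\frac{sp}{N}\ \text{ and }\ \frac{sp^2}{N}\ \text{ without interaction},\qquad \frac{sp}{N}\ \text{ and }\ \frac{s^2p}{N}\ \text{ with interaction}. \tag{1.1}
$$

See [23] for a recent account. These bounds leave open whether interaction helps at all.

Our main result gives the minimax rate for every fixed number $r$ of rounds. Without sparsity it is

$$
\min\Big\{1,\ \frac{p^2}{N}+\Big(\frac{p^3}{N}\Big)^{r}\Big\}. \tag{1.2}
$$

The lower bound holds for all private protocols, including those in which every individual speaks in every round. Under sparsity we show that the larger of the two non-interactive rates in (1.1) is the correct one, and we find its logarithmic factor. We also remove a factor $s$ from the interactive upper bound.

Several separations between levels of interaction are known. One round is separated from several for a parity problem in [16], and for large-margin classification and convex linear models in [8, 6]. Consecutive numbers of rounds are separated for pointer chasing in [15]. The gradient complexity of least squares is studied in [5], and the value of interaction between two servers that hold different covariates in [2]. These concern other problems or other modes of access to the data. To our knowledge, no lower bound depending on $r$ was available for unrestricted locally private regression.

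Our estimator is related to the work of Belloni, Chernozhukov and Kaul [4] on regression with error-in-variables. They combine a noise-corrected moment equation with nodewise regressions, as in [22, 20], to obtain scores that are orthogonal to the nuisance parameters. They also show that orthogonality fails for one nuisance, the correction to the Gram matrix, whose estimation error enters multiplied by the coefficient vector (their Theorem 3). Both observations have counterparts here. Orthogonal scores give the upper bound, through an iteration related to approximate Newton methods in distributed estimation [18, 14]. The directions in which orthogonality fails resemble the least favorable directions for the lower bound.

The lower bound is the main technical contribution. It uses a van Trees argument [12] together with the fact that a private message has Fisher information of small trace [3]. The new step is to perturb the covariance along the part of the coefficient vector that the analyst could not anticipate in the previous round. Because this direction depends on the transcript, we control the observed information in place of the expected one.

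Section 2 presents the model and the estimator, Section 3 the results, and Section 4 two applications. Proofs are in the appendices.

## 2. Model and Method

Individual $i=1,\dots,n$ holds a record $v_i=(x_i,y_i)\in\mathbb R^{p+1}$, where $p\ge2$. The records are i.i.d. with mean zero and covariance matrix $\Omega$. With $\Sigma=\mathrm E[xx^T]$ and $\gamma=\mathrm E[xy]$, the target is $\beta_0=\Sigma^{-1}\gamma$, so that

$$
y_i=x_i^T\beta_0+\xi_i,\qquad \mathrm E[x_i\xi_i]=0. \tag{2.1}
$$

The eigenvalues of $\Omega$ lie in $[1/\Lambda,\Lambda]$ for a known constant $\Lambda\ge2$. Since $\beta_0^T\Sigma\beta_0\le \mathrm E[y^2]$, we have $\|\beta_0\|\le\Lambda$. We write $e^j$ for the coordinate vectors, and $c,C$ for positive constants that depend at most on $\Lambda$.

Let $g(b)=\mathrm E[x(y-x^Tb)]=\Sigma(\beta_0-b)$. The orthogonal moment function for $\beta_{0j}$ is $(e^j-\mu^j)^Tg(b)$, where $\mu^j$ collects the coefficients of the regression of $x_j$ on the other covariates. The vector $e^j-\mu^j$ is proportional to $\Sigma^{-1}e^j$. Correcting a preliminary value $b$ with all $p$ of these functions therefore gives $\check\beta=b+\hat\Sigma^{-1}\hat g(b)$, and

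$$
\check\beta-\beta_0=\hat\Sigma^{-1}\{\hat g(b)-g(b)\}+\hat\Sigma^{-1}(\hat\Sigma-\Sigma)(b-\beta_0). \tag{2.2}
$$

The matrix $\Sigma$ is expensive to estimate privately, but its error enters the last term only through a product. This benefit is lost if the analyst computes $\hat g(b)=\hat\gamma-\hat\Sigma b$ from earlier reports, because the first term then contains $(\hat\Sigma-\Sigma)b$. To keep it, the individuals must evaluate the score at $b$ themselves, which takes a new round.

Second moments are measured by randomized response. Let $\kappa=\tanh(\varepsilon/2)$. To estimate $\omega(a)=a^T\Omega a$ for $\|a\|\le\Lambda$, each member of a group sends $Z\in\{-1,1\}$ with

$$
\mathrm P(Z=1\mid v)=\{1+\kappa\cos(a^Tv)\}/2. \tag{2.3}
$$

The likelihood ratio between two records is at most $(1+\kappa)/(1-\kappa)=e^\varepsilon$. For Gaussian records $\mathrm E[Z]=\kappa e^{-\omega(a)/2}$. We therefore set $\hat\omega(a)=F(\bar Z/\kappa)$, where $\bar Z$ is the group mean and $F$ is a fixed function with two bounded derivatives that equals $-2\log$ on $[e^{-\Lambda^3/2},1]$. A mixed moment $a^T\Omega a'$ is estimated from two groups by $\hat\omega((a+a')/2)-\hat\omega((a-a')/2)$.

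For sparsity level $s$, let $s'=\min\{p,\lceil1+4\Lambda^4\rceil s\}$. The map $\mathcal T$ keeps the $s'$ entries of a vector that are largest in absolute value and then projects on the ball of radius $\Lambda$. All groups below are disjoint.

**Algorithm 1** (Iterated orthogonal correction, with parameters $r$ and $J$).

*Step 1.* Set $\hat\beta^{(0)}=0$. In round 1, estimate each entry of $\Sigma$ on or above the diagonal, using groups of size $\lfloor n/\{2p(p+1)\}\rfloor$. Call the resulting symmetric matrix $\hat\Sigma$.

For $t=1,\dots,r$:

*Step 2.* In round $t$, publish $\hat\beta^{(t-1)}$ and estimate each entry of $g(\hat\beta^{(t-1)})$, using groups of size $\lfloor n/\{8p(r-t+1)^2\}\rfloor$. Call the result $\hat g_t$.

*Step 3.* Starting from $b=\hat\beta^{(t-1)}$, apply $J$ times the update
$$b\leftarrow\mathcal T\big(b+\Lambda^{-1}\{\hat g_t-\hat\Sigma(b-\hat\beta^{(t-1)})\}\big),$$
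and call the result $\hat\beta^{(t)}$.

The groups contain at most $n$ individuals in total. Step 3 computes a sparse version of $\check\beta$ by iterative hard thresholding [13] and needs no communication. When $J=1$, the matrix $\hat\Sigma$ is not used and need not be estimated.

## 3. Main Results

We begin with the class of distributions and the class of protocols.

**Condition A.** *The records are i.i.d. $N(0,\Omega)$, the eigenvalues of $\Omega$ lie in $[1/\Lambda,\Lambda]$, and $\|\beta_0\|_0\le s$, where $1\le s\le p$.*

Under Condition A the error in (2.1) is Gaussian and independent of the covariates. The lower bounds therefore rely on neither misspecification nor ill-conditioning. Taking $s=p$ removes the sparsity restriction.

**Condition B.** *(i) A public seed $T_0$ is independent of the records. In round $t=1,\dots,r$, each individual $i$ sends $Z_{it}\sim Q_{it}(\cdot\mid v_i,T_{t-1})$, independently across $i$ given the records and $T_{t-1}$. The transcript becomes $T_t=(T_{t-1},Z_{1t},\dots,Z_{nt})$, and the estimator is a function of $T_r$.*

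*(ii) Each kernel has a jointly measurable density $q_{it}(z\mid v,T_{t-1})$ with respect to $Q_{it}(\cdot\mid0,T_{t-1})$, equal to one at $v=0$. For a given $\varepsilon\in(0,1]$, the functions*
$$\phi_{it}(v)=\prod_{l\le t}q_{il}(Z_{il}\mid v,T_{l-1})$$
*satisfy $\phi_{it}(v)\le e^\varepsilon\phi_{it}(v')$ for all $i,t,v,v'$ and all transcripts.*

Condition B(ii) is the likelihood-ratio form of the requirement that the transcript be $\varepsilon$-differentially private in each record. Messages may be of any length, and the privacy budget may be spread over the rounds in any way. The case $r=1$ is the non-interactive model with shared randomness.

Let $\mathcal R_r(s)$ be the infimum, over procedures obeying Condition B, of the supremum of $\mathrm E\|\hat\beta-\beta_0\|^2$ under Condition A. Put

$$
\lambda=\frac{sp^2\log(ep/s)}{N},\qquad \vartheta=1-\frac1{4\Lambda^2}.
$$

**Theorem 1** (Upper bound). *For all $n,p,s$ and $r\ge1$,*

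$$
\mathcal R_r(s)\le C\big[\min\{1,\lambda/p\}+\min\{\vartheta,C\lambda\}^r\big].
$$

*The bound is attained by the zero estimator or by Algorithm 1 with at most $r$ rounds, in polynomial time and with at most one bit per individual.*

With logarithmically many rounds the risk is at most $Csp\log(ep/s)/N$, which is linear in $s$. The next theorem shows that for $s=p$, where $\lambda=p^3/N$, both terms of Theorem 1 are necessary.

**Theorem 2** (Lower bound for any number of rounds). *There is an absolute constant $c>0$ such that, for all $n,p$ and $r\ge1$,*

$$
\mathcal R_r(p)\ge c\Big[\frac{p^2}{p^2+N}+\Big(\frac{c\,p^3}{p^3+N}\Big)^r\Big].
$$

The first term is the familiar cost of estimating $p$ means privately [10, 11]. The second is the cost of limited interaction. The constants in both theorems are free of $r$, so we can also count the rounds needed to make the second term negligible.

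**Corollary 1** (Minimax rate and number of rounds). *(i) For each fixed $r$, $\mathcal R_r(p)$ is of order (1.2), with constants depending only on $r$ and $\Lambda$.*

*(ii) Fix a sufficiently large constant $C_*$ and let $N\ge p^2$. The least $r$ such that $\mathcal R_r(p)\le C_*p^2/N$ is of order*

$$
1+\frac{\log(N/p^2)}{\log(2+N/p^3)}.
$$

Suppose that $N/p^2\to\infty$. Then a fixed number $r\ge2$ of rounds attains the rate $p^2/N$ if and only if $N\gtrsim p^{3+1/(r-1)}$. A single round loses a factor $p$ for all $N\ge p^3$. When $N\le p^3$, no private protocol needs fewer rounds than gradient descent, up to a constant factor.

### 3.1. Sparse coefficients without interaction

Sparsity reduces the number of entries of $\Sigma$ that affect $\beta_0$, but a non-interactive protocol does not know which ones they are.

**Theorem 3** (Non-interactive rate). *For $2\le s\le p$,*

$$
\mathcal R_1(s)\asymp\min\Big\{1,\ \frac{sp^2\log(ep/s)}{n\varepsilon^2}\Big\}.
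$$

The restriction $s\ge2$ is natural, since for $s=1$ the vector $\beta_0$ is determined by $\gamma$ and the diagonal of $\Sigma$. We do not claim that Theorem 1 is sharp when $s\ll p$ and $r\ge2$, and we do not track the dependence on $\Lambda$.

### 3.2. Subgaussian records

The upper bound uses normality only through the report (2.3), so it extends to the following class.

**Condition C.** *The records are i.i.d., $\mathrm E\exp(a^Tv)\le\exp(\Lambda\|a\|^2/2)$ for all $a$, $\Omega\succeq I/\Lambda$, and $\|\beta_0\|_0\le s$.*

**Corollary 2.** *With Condition C in place of Condition A, the lower bounds of Theorems 2 and 3 are unchanged, and the bound of Theorem 1 holds with $N/\log^2(en)$ in place of $N$.*

## 4. Examples

### 4.1. Stochastic convex optimization

The risk $b\mapsto\mathrm E(y-x^Tb)^2$ is smooth and strongly convex, and its excess over the minimum is within a factor $\Lambda$ of $\|b-\beta_0\|^2$. Fix $r$, and let $\alpha$ be smaller than a constant depending on $r$ and $\Lambda$. By Corollary 1, the sample size needed for expected excess risk $\alpha$ is

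$$
n\asymp\frac1{\varepsilon^2}\Big(\frac{p^2}{\alpha}+\frac{p^3}{\alpha^{1/r}}\Big).
$$

At $\alpha=1/p$ this is $p^{3+1/r}/\varepsilon^2$, so each additional round saves a power of the dimension. If $n\varepsilon^2\le p^3$, Theorem 2 shows that order $\log(1/\alpha)$ rounds are necessary. This answers the question of [19] for well-conditioned least squares, with no restriction on the algorithm.

### 4.2. One node of a graphical model

View $v$ as a Gaussian graphical model. The coefficients linking the node $y$ to the other nodes form the vector $\beta_0$. In the distributions used to prove Theorem 3, all but $s+1$ nodes are isolated. The rate of Theorem 3 is therefore also the non-interactive minimax rate for these coefficients when the whole graph has degree at most $s$. The quadratic cost in $p$ is paid even though the node of interest is announced in advance.

## Appendix A. Proofs of Section 3

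### Proof of Theorem 1

Let $k=\min\{2s',p\}$ and $\delta=\lambda/p$. For a vector, let $\|\cdot\|_{(k)}$ be the largest Euclidean norm of $k$ of its entries. For a matrix, let it be the largest operator norm of a $k\times k$ submatrix. Put

$$
e_t=\|\hat\beta^{(t)}-\beta_0\|,\qquad \eta_t=\|\hat g_t-g(\hat\beta^{(t-1)})\|_{(k)},\qquad D=\|\hat\Sigma-\Sigma\|_{(k)}.
$$

**Step 1 (One update).** The vector in braces in Step 3 of the algorithm equals

$$
\Sigma(\beta_0-b)+\{\hat g_t-g(\hat\beta^{(t-1)})\}-(\hat\Sigma-\Sigma)(b-\hat\beta^{(t-1)}).
$$

The vector $b-\hat\beta^{(t-1)}$ is $k$-sparse, and $\|I-\Sigma/\Lambda\|_{op}\le1-\Lambda^{-2}$. By Lemma 1, the updated value $b^+$ satisfies

$$
\|b^+-\beta_0\|\le\Big(1-\frac1{2\Lambda^2}\Big)\|b-\beta_0\|+\eta_t+D\|b-\hat\beta^{(t-1)}\|. \tag{A.1}
$$

**Step 2 (Measurement errors).** For a group of size $m\ge1$, put $\sigma_m=(m\varepsilon^2)^{-1/2}$. Since $\kappa\ge\varepsilon/3$, the bounded differences inequality shows that $\hat\omega(a)-\mathrm E\hat\omega(a)$ is $C\sigma_m$-subgaussian. First and second order Taylor bounds for $F$ show that the bias is at most $C\min\{\sigma_m,\sigma_m^2\}$.

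Given the past, distinct entries are estimated independently. The $k$-sparse unit vectors have $1/4$-nets, taken support by support, of total size at most $\exp\{Cs\log(ep/s)\}$. When the groups are nonempty, a union bound over these nets gives

$$
\mathrm E\eta_t^2\le C(r-t+1)^2\delta,\qquad (\mathrm ED^{2r})^{1/(2r)}\le C\Big(\sqrt\lambda+\sqrt{rp^2/N}+\lambda\Big). \tag{A.2}
$$

The last term bounds the bias, which contributes at most $Ckp^2/N$ to $D$.

**Step 3 (Conclusion).** Let $c_0$ be a small constant. If $\delta>c_0$, the zero estimator suffices. Assume that $\delta\le c_0$.

First take $J=1$ and replace $r$ by $\min\{r,\lceil\log\delta/\log\vartheta\rceil\}$. The groups in Step 2 of the algorithm are nonempty because $n\ge p/\delta$. By (A.1), $e_t\le\vartheta e_{t-1}+\eta_t$. Minkowski's inequality and (A.2) give a risk of at most $C(\delta+\vartheta^r)$. This bound also holds for the original $r$.

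It remains to obtain the bound $C\{\delta+(C\lambda)^r\}$ when $\lambda\le c_0$. Suppose first that $r\le r_0=1+\lceil\log_2p\rceil$. All groups are nonempty because $n\ge p^2/c_0$. Take the least $J$ with $\vartheta^J\le\sqrt\lambda$, and put $Y=\sqrt\lambda+4\Lambda^2D$. On the event $\{Y\le1/2\}$, we iterate (A.1) with $\|b-\hat\beta^{(t-1)}\|\le\|b-\beta_0\|+e_{t-1}$ to get

$$
e_t\le Ye_{t-1}+4\Lambda^2\eta_t .
$$

On the complement, $e_r\le2\Lambda\le2\Lambda(2Y)^r$. In both cases

$$
e_r\le2\Lambda(2Y)^r+4\Lambda^2\sum_{t\le r}2^{t-r}\eta_t .
$$

Since $r_0\le Cs\log(ep/s)$, (A.2) gives $\mathrm Ee_r^2\le C\{\delta+(C_1\lambda)^r\}$, where $C_1$ does not depend on $c_0$. Choose $c_0\le1/(2C_1)$. Then $(C_1\lambda)^{r_0}\le C_1\delta$, so for $r>r_0$ it suffices to use $r_0$ rounds. ∎

### Proof of Theorem 2

All constants in this proof are absolute. We identify $\mathbb R^p$ with the first $p$ coordinates of $\mathbb R^{p+1}$, give symmetric matrices the Frobenius inner product, and write $\varphi_\Omega$ for the $N(0,\Omega)$ density. Step 1 reduces the theorem to two inequalities, which Steps 2 to 6 establish.

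**Step 1 (Main argument).** Let $\Theta=\{\Omega:\|\Omega-I\|_{op}<1/3\}$. On $\Theta$, Condition A holds with $s=p$, and

$$
\tfrac34I\preceq\Sigma^{-1}\preceq\tfrac32I,\qquad\|\gamma\|\le\tfrac13,\qquad \|\beta_0\|\le\tfrac12 .
$$

Draw $\Omega$ from the density on $\Theta$ proportional to $\exp(-\nu\|\Omega-I\|_F^2/2)$, where $\nu=C_0p$. A standard Gaussian symmetric matrix has expected operator norm at most $C\sqrt p$. We can thus fix $C_0$ so that $\mathrm P(\|\Omega-I\|_{op}\le1/8)\ge1/2$.

Let $\chi:\Theta\to[0,1]$ be smooth and compactly supported, equal to one when $\|\Omega-I\|_{op}\le1/8$, and with $\|\nabla\chi\|_F\le C$. Such a function is obtained by mollifying a Lipschitz function of $\|\Omega-I\|_{op}$. Define

$$
b=b(\Omega)=\chi(\Omega)\beta_0(\Omega).
$$

Let $K=\lfloor p/2\rfloor$. Given $\Omega$, draw an auxiliary sample $G=(G_1,\dots,G_K)$ i.i.d. from $N(0,\Omega-I/3)$, independently of the records and the protocol. Call a symmetric $p\times p$ matrix $B=B(T_t,G)$ *admissible at time $t$* if $0\preceq B\preceq I$ and $\operatorname{tr}B\ge p/2$. Set

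$$
U_t=\inf\{\mathrm E[b^TBb]:B\text{ admissible at time }t\}.
$$

For any estimator, the projection $B$ on the orthogonal complement of $\hat\beta$ is admissible at time $r$, and $b^TBb\le\|\hat\beta-\beta_0\|^2$. The maximal risk is therefore at least $U_r$.

With $\Xi=p^2+N/p$, we will show that

$$
U_0\ge c,\qquad U_t\ge\frac{cp^2}{p^2+N}\quad(0\le t\le r), \tag{A.3}
$$

$$
U_t\ge\frac{c\,p^2U_{t-1}^2}{p+\Xi U_{t-1}}\quad(1\le t\le r). \tag{A.4}
$$

By (A.3), $\Xi U_{t-1}\ge cp$. Then (A.4) gives $U_t\ge cp^3U_{t-1}/(p^3+N)$. Iterating from $U_0\ge c$ and combining with (A.3) proves the theorem.

**Step 2 (The posterior).** Fix $t$ and write $\phi_i=\phi_{it}$. Condition B gives $e^{-\varepsilon}\le\phi_i\le e^\varepsilon$, so the variance of $\phi_i$ under any distribution is at most $3\varepsilon^2$. Let $L_i=L_{it}=\int\phi_i\varphi_\Omega$, which lies in $[1/e,e]$.

Given $\Omega$, the transcript $T_t$ has density $\prod_iL_i$ with respect to its law when all records are zero. Given $(\Omega,T_t)$, the records are independent with densities $\phi_i\varphi_\Omega/L_i$. Hence, for integrable $h_1,\dots,h_n$,

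$$
\mathrm E_\Omega\prod_i\mathrm E_\Omega[h_i(v_i)\mid T_t]=\prod_i\mathrm E_\Omega[h_i(v_i)]. \tag{A.5}
$$

The posterior density of $\Omega$ given $(T_t,G)$ is

$$
f(\Omega)\propto e^{-\nu\|\Omega-I\|_F^2/2}\prod_{l\le K}\varphi_{\Omega-I/3}(G_l)\prod_{i\le n}L_i(\Omega). \tag{A.6}
$$

It is smooth and positive on $\Theta$. Let $u_1,\dots,u_p$ be smooth, compactly supported vector fields on $\Theta$, which may depend on $(T_t,G)$, and let $B$ be admissible at time $t$. We apply Lemma 2 conditionally on $(T_t,G)$, and then use the Cauchy–Schwarz inequality and $B^2\preceq B$. This gives

$$
\Big|\mathrm E\sum_{j\le p}\partial_{u_j}(Bb)_j\Big|\le\big(\mathrm E[b^TBb]\big)^{1/2}\,\mathcal I^{1/2},\qquad \mathcal I=\sum_{j\le p}\mathrm E(\operatorname{div}_fu_j)^2 . \tag{A.7}
$$

**Step 3 (Proof of (A.3)).** Take $u_j=\chi\Delta_j$, where $\Delta_j=e^j(e^{p+1})^T+e^{p+1}(e^j)^T$. Since $\partial_{\Delta_j}\beta_0=\Sigma^{-1}e^j$,

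$$
\sum_j\partial_{u_j}(Bb)_j=\chi^2\operatorname{tr}(B\Sigma^{-1})+\sum_j(\partial_{\Delta_j}\chi)(Bb)_j\ge\tfrac38p\chi^2-C\|Bb\| .
$$

We have $\operatorname{div}_fu_j=\partial_{\Delta_j}\chi+\chi\,\partial_{\Delta_j}\log f$, and we bound the contribution of each term to $\mathcal I$. The cutoff contributes at most $C$. The prior contributes at most $C\nu^2\mathrm E\|\gamma\|^2\le Cp^2$. The auxiliary sample contributes at most $CKp\le Cp^2$.

For the transcript, $\partial_{\Delta_j}\log L_i=\mathrm E_\Omega[\partial_{\Delta_j}\log\varphi_\Omega(v_i)\mid T_t]$. By (A.5) these variables are centered and uncorrelated across $i$. Lemma 3 gives $\sum_j(\partial_{\Delta_j}\log L_i)^2\le C\varepsilon^2$. The transcript thus contributes at most $CN$, and nothing when $t=0$. As $\mathrm E\chi^2\ge1/2$, (A.7) yields (A.3).

**Step 4 (Directions for round $t$).** Let $t\ge1$. Let $d_i(v)\in\mathbb R^p$ be the gradient, in the first $p$ coordinates, of the convolution $\phi_i*\varphi_{I/3}$. The function $d_i$ depends on $(T_{t-1},Z_{it})$ and not on $\Omega$. By Lemma 3, $\|d_i(v)\|^2\le9\varepsilon^2$. Define

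$$
S(v)=\frac1{9N}\sum_i\int d_i(v)d_i(v)^T\,Q_{it}(dZ_{it}\mid0,T_{t-1}),\qquad A=\Big(I+\sum_{l\le K}S(G_l)\Big)^{-1}.
$$

The messages of round $t$ have been integrated out, so $A$ is a function of $(T_{t-1},G)$. Since $\operatorname{tr}S(v)\le1$, Lemma 4 shows that $A$ is admissible at time $t-1$. Consequently

$$
a:=\mathrm E[b^TAb]\ge U_{t-1}.
$$

For $z\in\mathbb R^p$, let $\iota_jz=e^jz^T+z(e^j)^T$. This perturbation changes $\Sigma$ and leaves $\gamma$ fixed. We take

$$
w=Ab,\qquad u_j=\iota_jw .
$$

Note that $\|w\|\le1$ and $\mathrm E\|w\|^2\le a$. Differentiating $b=\chi\Sigma^{-1}\gamma$ gives

$$
\partial_{\iota_jz}b=-\Sigma^{-1}\{e^j\,b^Tz+b_jz\}+2\beta_0\,(e^j)^T(\nabla\chi)z . \tag{A.8}
$$

Putting $z=w=\chi A\beta_0$, we obtain

$$
\sum_j\partial_{u_j}(Bb)_j=-\operatorname{tr}(B\Sigma^{-1})\,b^TAb-(Bb)^T\Sigma^{-1}w+2(Bb)^T(\nabla\chi)A\beta_0 .
$$

The last two terms are at most $C\|Bb\|$ in absolute value. By (A.7),

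$$
\tfrac38pa\le\big(\mathrm E[b^TBb]\big)^{1/2}\,(C+\mathcal I^{1/2}).
$$

The function $a\mapsto a^2/(p+\Xi a)$ is increasing. So (A.4) follows once we prove

$$
\mathcal I\le C(p+\Xi a). \tag{A.9}
$$

**Step 5 (Proof of (A.9)).** The second identity of Lemma 2, applied conditionally on $(T_t,G)$, gives

$$
\mathcal I=\mathrm E\sum_j\operatorname{tr}\{(\nabla u_j)^2\}-\mathrm E\sum_j\nabla^2\log f[u_j,u_j].
$$

We treat the first sum and then the three factors of (A.6).

*The fields.* The Jacobian of $u_j$ is $\iota_jA\nabla b$. By cyclicity of the trace and (A.8),

$$
\operatorname{tr}\{(\nabla u_j)^2\}\le\|A(\nabla b)\iota_j\|_F^2\le C(1+pb_j^2).
$$

The sum over $j$ is at most $Cp$.

*The prior.* Its contribution is $\nu\,\mathrm E\sum_j\|u_j\|_F^2\le Cp^2a$.

*The auxiliary sample.* Let $P=(\Omega-I/3)^{-1}\preceq3I$. For symmetric $\Delta$,

$$
-\nabla^2\log\varphi_{\Omega-I/3}(G_l)[\Delta,\Delta]=G_l^TP\Delta P\Delta PG_l-\tfrac12\operatorname{tr}\{(P\Delta)^2\}\le3\|\Delta PG_l\|^2 .
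$$

For any vector $h$ we have $\sum_j\|u_jh\|^2\le2p(w^Th)^2+2\|w\|^2\|h\|^2$. The contribution is therefore at most $Cp\,\mathrm E[V\|w\|^2]$, where $V=\|\sum_lG_lG_l^T\|_{op}$. The standard bound on the norm of a Gaussian matrix gives $\mathrm P\{V>C(p+x)\}\le e^{-x}$ for $x>0$, so $\mathrm E(V-Cp)_+\le C$. The contribution is thus at most $C(p^2a+p)$.

*The transcript.* With the tensors $\mathsf D^k$ of Lemma 3, define symmetric $p\times p$ matrices $M_i$ and $R_i$ by

$$
M_i=\int d_id_i^T\,\varphi_{\Omega-I/3},\qquad z^TR_iz=\frac1{L_i}\sum_{j\le p}\mathsf D^4_\Omega\phi_i[e^j,e^j,z,z].
$$

Put $M=\sum_iM_i$ and $R=\sum_iR_i$. Because $\varphi_\Omega=\varphi_{I/3}*\varphi_{\Omega-I/3}$,

$$
\mathsf D^{k+1}_\Omega\phi_i[\,\cdot\,,\dots,\cdot\,,z]=\mathsf D^k_{\Omega-I/3}(z^Td_i).
$$

By Lemma 3, the squared norm of this tensor is at most $3^kk!\,z^TM_iz$. Taking $k=1$ and $k=3$, and recalling the bound on $d_i$, we get

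$$
\sum_j(\partial_{\iota_jz}L_i)^2\le3z^TM_iz,\qquad (z^TR_iz)^2\le C_2\,p\|z\|^2z^TM_iz,\qquad \operatorname{tr}M_i\le9\varepsilon^2 . \tag{A.10}
$$

Lemma 3 also gives $\sum_j\nabla^2L_i[\iota_jz,\iota_jz]=L_i\,z^TR_iz$. Hence

$$
-\sum_{i,j}\nabla^2\log L_i[u_j,u_j]\le Cw^TMw-w^TRw .
$$

Step 6 shows that there is a random variable $W\ge0$ with

$$
-R\preceq CM+(C\Xi+W)I,\qquad \mathrm EW\le Cp . \tag{A.11}
$$

The transcript thus contributes at most $C\{\mathrm E[w^TMw]+\Xi a+p\}$.

It remains to bound $\mathrm E[w^TMw]$. Given $(\Omega,T_{t-1},G)$, the vector $w$ is fixed, and $Z_{it}$ has density $L_{it}/L_{i,t-1}\le e^2$ with respect to $Q_{it}(\cdot\mid0,T_{t-1})$. Let $G_0$ be one more independent draw from $N(0,\Omega-I/3)$. Then

$$
\mathrm E[w^TMw]\le9e^2N\,\mathrm E[b^TAS(G_0)Ab]\le\frac{36e^2N}{K+1}\,a\le\frac{CN}{p}\,a .
$$

The middle inequality is Lemma 4, applied conditionally on $(\Omega,T_{t-1})$. Adding the four contributions proves (A.9).

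**Step 6 (Proof of (A.11)).** We use the method of mixtures; see [9]. Fix $\Omega$. We have $R_i=\mathrm E_\Omega[H(v_i)\mid T_t]$, where the matrix $H$ has entries $H_{kl}=\sum_{j\le p}\partial_j^2\partial_k\partial_l\varphi_\Omega/\varphi_\Omega$ and mean zero. By (A.5), every deterministic matrix $\Psi$ satisfies

$$
\mathrm E_\Omega\prod_i(1+\langle\Psi,R_i\rangle)=1 . \tag{A.12}
$$

By (A.10), $|z^TR_iz|\le C\varepsilon\sqrt p$ for $\|z\|\le2$, and

$$
|\operatorname{tr}R_i|\le\sum_{l\le p}\{C_2p(M_i)_{ll}\}^{1/2}\le Cp\varepsilon .
$$

Let $\theta=c_1/p$. We take $c_1$ so small that $|\langle\Psi,R_i\rangle|\le1/2$ both for $\Psi=-\theta zz^T$ with $\|z\|\le2$ and for $\Psi=\theta I/(p+2)$. Put $X=-\theta R-4C_2p\theta^2M$. Since $1+x\ge e^{x-x^2}$ for $|x|\le1/2$, (A.10) and (A.12) give

$$
\mathrm E_\Omega e^{z^TXz}\le1\quad(\|z\|\le2),\qquad \mathrm E_\Omega\exp\Big(\frac{\theta\operatorname{tr}R}{p+2}\Big)\le e^{C\theta^2N}. \tag{A.13}
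$$

The ball of radius 2 contains the ball of radius 1 centered at a leading unit eigenvector of $X$. The average of $z^TXz$ over this smaller ball is $\lambda_{\max}(X)+\operatorname{tr}X/(p+2)$. We average the first bound in (A.13) over the larger ball and apply Jensen's inequality on the smaller one, which yields

$$
\mathrm E_\Omega\exp\Big\{\lambda_{\max}(X)+\frac{\operatorname{tr}X}{p+2}\Big\}\le2^p .
$$

Now apply Markov's inequality to this bound and to the second bound in (A.13), and recall that $\operatorname{tr}M\le9N$. For every $x>0$, with probability at least $1-2e^{-x}$,

$$
\lambda_{\max}(X)\le p+2x+C\theta^2N .
$$

Dividing by $\theta$ gives $\lambda_{\max}(-R-4C_2c_1M)\le C(\Xi+px)$. Integrating this tail bound proves (A.11), and with it the theorem. ∎

### Proof of Corollary 1

Part (i) combines Theorems 1 and 2 with $\lambda=p^3/N$.

For part (ii), let $q$ be either $\min\{\vartheta,Cp^3/N\}$ or $cp^3/(p^3+N)$, where we may assume $c\le1/2$. In both cases $\log(1/q)\asymp\log(2+N/p^3)$. By Theorem 1, it suffices that $q^r\le p^2/N$ for the first value. By Theorem 2, it is necessary that $cq^r\le C_*p^2/N$ for the second. Solving for $r$ and using $r\ge1$ gives the claim. ∎

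### Proof of Theorem 3

The upper bound is Theorem 1 with $r=1$. For the lower bound we hide a correlation at a location unknown to the protocol and average a chi-square bound over that location. Arguments of this type appear in [7, 1].

**Step 1 (Construction).** Let $m=\lfloor p/2\rfloor$, $k=\min\{s-1,m\}$ and $q=\lfloor m/k\rfloor$. Then $k\log(2q)\ge cs\log(ep/s)$. Let $x'$ and $x''$ be the first and second sets of $m$ covariates.

Draw $a$ uniformly from $\{1,\dots,m\}$. Independently, draw a unit vector $u\in\mathbb R^m$ as follows. In each of $k$ disjoint blocks of size $q$, independently, choose one coordinate and a sign uniformly, and set that coordinate to $\pm k^{-1/2}$. Then $\mathrm E[uu^T]\preceq2I/m$.

For $0<\rho\le1/4$, let $\mathrm P_{a,u}$ be the centered Gaussian law whose covariance is the identity except that

$$
\operatorname{cov}(x'_a,y)=1/4,\qquad \operatorname{cov}(x'_a,x'')=\rho u .
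$$

Its eigenvalues lie in $[1/2,2]$, and in the coordinates $(x',x'')$,

$$
\beta_0=\frac{(e^a,-\rho u)}{4(1-\rho^2)}.
$$

Thus Condition A holds. Write $\mathrm P_a$ for the same law with $\rho=0$.

**Step 2 (Information in one message).** Let $h_j$ be the orthonormal Hermite polynomials. By Mehler's formula and the Hermite addition formula, the density of $\mathrm P_{a,u}$ with respect to $N(0,I)$ is

$$
\sum_{j\ge l\ge0}\binom jl^{1/2}\rho^l4^{l-j}\,h_j(x'_a)\,h_{j-l}(y)\,h_l(u^Tx'').
$$

The terms with $l=0$ form the density of $\mathrm P_a$. For a function $\phi$ with values in $[e^{-\varepsilon},e^\varepsilon]$, it follows that

$$
\mathrm E_{a,u}\phi-\mathrm E_a\phi=\sum_{j\ge l\ge1}\binom jl^{1/2}\rho^l4^{l-j}\langle\Phi_{ajl},u^{\otimes l}\rangle .
$$

Here the symmetric tensor $\Phi_{ajl}$ represents isometrically the Hermite component of $\phi$ of degree $j$ in $x'_a$, degree $j-l$ in $y$, degree $l$ in $x''$, and degree zero in the other variables. These components are orthogonal to each other and to the constants. Hence $\sum_{a,j,l}\|\Phi_{ajl}\|_F^2\le3\varepsilon^2$.

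Since $\|u\|=1$,

$$
\mathrm E\langle\Phi,u^{\otimes l}\rangle^2\le\mathrm E\|\Phi[u,\cdot\,,\dots,\cdot\,]\|_F^2\le2\|\Phi\|_F^2/m .
$$

Also $\sum_{j\ge l\ge1}\binom jl\rho^{2l}16^{l-j}\le C\rho^2$. The Cauchy–Schwarz inequality, followed by averaging over $u$ and $a$, gives

$$
\mathrm E(\mathrm E_{a,u}\phi-\mathrm E_a\phi)^2\le C\rho^2\varepsilon^2/m^2 . \tag{A.14}
$$

**Step 3 (Conclusion).** The seed is independent of $(a,u)$, and the messages are independent given $(a,u,T_0)$. We compare the law of each message under $\mathrm P_{a,u}$ with its law under $\mathrm P_a$, and bound the Kullback–Leibler divergence by the chi-square divergence. Applying (A.14) to $\phi=q_{i1}(z\mid\cdot\,,T_0)$ and integrating over $z$, we obtain

$$
I(u;T_1\mid a)\le CN\rho^2/p^2 .
$$

Take $\rho^2=c\min\{1,kp^2\log(2q)/N\}$, with $c$ small enough that this information is at most $\tfrac14k\log(2q)$.

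The blocks of $u$ are independent. For at least $k/2$ of them, the information with $T_1$ given $a$ is therefore at most $\tfrac12\log(2q)$. By Fano's inequality, the error probability $\pi$ of any guess of such a block satisfies $\pi+\mathsf h(\pi)\ge1/2$, where $\mathsf h$ is the binary entropy in bits. Thus $\pi\ge1/20$.

Now guess each block by rounding the corresponding block of $\hat\beta$ to the nearest possible value. Each wrong guess implies a squared error of at least $\rho^2/(32k)$ in that block. The average risk is hence at least $c\rho^2\ge c'\min\{1,\lambda\}$. ∎

### Proof of Corollary 2

Condition A implies Condition C, so the lower bounds persist. For the upper bound, replace $\cos(a^Tv)$ in (2.3) by $\min\{(a^Tv)^2/\tau,1\}$ with $\tau=C\log(en)$, and set $\hat\omega(a)=\tau\bar Z/\kappa$. The bias is at most $\mathrm E\{(a^Tv)^2-\tau\}_+\le C/n$. Step 2 of the proof of Theorem 1 then holds with $\sigma_m=\log(en)(m\varepsilon^2)^{-1/2}$. The rest of that proof does not use normality. ∎

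## Appendix B. Auxiliary Lemmas

The following facts are standard or are small variations of known ones. Proofs are included so that the paper is self-contained. The first is the relaxed thresholding bound behind analyses such as [13].

**Lemma 1.** *If $\|\beta_0\|_0\le s$, $\|\beta_0\|\le\Lambda$ and $k=\min\{2s',p\}$, then for every $z\in\mathbb R^p$,*

$$
\|\mathcal T(z)-\beta_0\|\le\Big(1+\frac1{2\Lambda^2}\Big)\|z-\beta_0\|_{(k)} .
$$

*Proof.* Projection on the ball does not increase the distance to $\beta_0$, so the claim is clear if $s'=p$. Otherwise let $S$ be the retained set and $S_0$ the support of $\beta_0$. Then $z_S-\beta_0=(z-\beta_0)_{S\cup S_0}-z_{S_0\setminus S}$. Every discarded entry is at most every retained entry in absolute value, so

$$
\|z_{S_0\setminus S}\|^2\le\frac{s}{s'-s}\|z_{S\setminus S_0}\|^2\le\frac1{4\Lambda^4}\|z-\beta_0\|_{(k)}^2 .
$$

The triangle inequality completes the proof. ∎

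The next lemma consists of integration by parts and the integrated Bochner identity.

**Lemma 2.** *Let $f$ be a smooth positive density on an open subset of a Euclidean space, $u$ a smooth compactly supported vector field, and $\psi$ a smooth function. With $\operatorname{div}_fu=\operatorname{div}u+\langle u,\nabla\log f\rangle$,*

$$
\mathrm E_f[\partial_u\psi]=-\mathrm E_f[\psi\operatorname{div}_fu],\qquad \mathrm E_f(\operatorname{div}_fu)^2=\mathrm E_f\big[\operatorname{tr}\{(\nabla u)^2\}-\nabla^2\log f[u,u]\big].
$$

*Proof.* The first identity says that $\operatorname{div}(\psi fu)$ integrates to zero. Direct differentiation gives

$$
\partial_u\operatorname{div}_fu=\operatorname{div}_f(\partial_uu)-\operatorname{tr}\{(\nabla u)^2\}+\nabla^2\log f[u,u].
$$

The first term on the right has mean zero. Apply the first identity with $\psi=\operatorname{div}_fu$. ∎

**Lemma 3.** *Let $h$ be bounded and measurable, let $v\sim N(0,\Omega)$ with $\Omega\succeq I/3$, and let $\mathsf D^k_\Omega h$ be the $k$th derivative of $\mu\mapsto\mathrm Eh(v+\mu)$ at zero. For $k\ge1$,*

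$$
\|\mathsf D_\Omega^kh\|_F^2\le3^kk!\operatorname{var}h(v).
$$

*Moreover, $L(\Omega)=\int h\varphi_\Omega$ satisfies $\partial_\Delta L=\tfrac12\langle\Delta,\mathsf D^2_\Omega h\rangle$ and $\nabla^2L[\Delta,\Delta]=\tfrac14\langle\Delta\otimes\Delta,\mathsf D^4_\Omega h\rangle$.*

*Proof.* For $\Omega=I$, Parseval's identity for the Hermite expansion reads $\operatorname{var}h(v)=\sum_{k\ge1}\|\mathsf D_I^kh\|_F^2/k!$. In general we apply this to $h\circ\Omega^{1/2}$ and multiply the tensors by $(\Omega^{-1/2})^{\otimes k}$. The last two formulas follow from the heat equation $\partial_\Delta\varphi_\Omega=\tfrac12\langle\Delta,\nabla_v^2\varphi_\Omega\rangle$. ∎

The last lemma adapts an exchangeability argument of Mourtada and Rosasco [17] to summands of arbitrary rank.

**Lemma 4.** *Let $S_0,\dots,S_K$ be i.i.d. positive semidefinite matrices with trace at most one, and let $A=(I+S_1+\dots+S_K)^{-1}$. Then $\operatorname{tr}(I-A)\le K$, and for every fixed vector $b$,*

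$$
\mathrm E[b^TAS_0Ab]\le\frac4{K+1}\mathrm E[b^TAb].
$$

*Proof.* The first claim follows from $I-A\preceq S_1+\dots+S_K$. For the second, let $A_+=(A^{-1}+S_0)^{-1}\preceq A$. The resolvent identity gives

$$
S_0^{1/2}A=(I+S_0^{1/2}AS_0^{1/2})S_0^{1/2}A_+ ,
$$

so $\|S_0^{1/2}Ab\|\le2\|S_0^{1/2}A_+b\|$. By exchangeability,

$$
(K+1)\,\mathrm E[b^TA_+S_0A_+b]=\mathrm E[b^TA_+(A_+^{-1}-I)A_+b]\le\mathrm E[b^TA_+b]\le\mathrm E[b^TAb].
$$

Combining the two bounds proves the claim. ∎

## References

[1] J. Acharya, C. Canonne and H. Tyagi. Inference under information constraints I: lower bounds from chi-square contraction. *IEEE Trans. Inform. Theory*, 2020.

[2] A. Auddy, T. T. Cai and A. Chakraborty. Interaction and minimax rates in differentially private vertical federated linear regression. arXiv:2612.06230, 2026.

[3] L. P. Barnes, W.-N. Chen and A. Özgür. Fisher information under local differential privacy. *IEEE J. Sel. Areas Inform. Theory*, 2020.

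[4] A. Belloni, V. Chernozhukov and A. Kaul. Confidence bands for coefficients in high dimensional linear models with error-in-variables. arXiv preprint, 2017.

[5] M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. *COLT*, 2020.

[6] Y. Dagan and V. Feldman. Interaction is necessary for distributed learning with privacy or communication constraints. *STOC*, 2020.

[7] Y. Dagan and O. Shamir. Detecting correlations with little memory and communication. *COLT*, 2018.

[8] A. Daniely and V. Feldman. Locally private learning without interaction requires separation. *NeurIPS*, 2019.

[9] V. H. de la Peña, T. L. Lai and Q.-M. Shao. *Self-Normalized Processes*. Springer, 2009.

[10] J. Duchi, M. Jordan and M. Wainwright. Minimax optimal procedures for locally private estimation. *J. Amer. Statist. Assoc.*, 2018.

[11] J. Duchi and R. Rogers. Lower bounds for locally private estimation via communication complexity. *COLT*, 2019.

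[12] R. Gill and B. Levit. Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli*, 1995.

[13] P. Jain, A. Tewari and P. Kar. On iterative hard thresholding methods for high-dimensional M-estimation. *NeurIPS*, 2014.

[14] M. Jordan, J. Lee and Y. Yang. Communication-efficient distributed statistical inference. *J. Amer. Statist. Assoc.*, 2019.

[15] M. Joseph, J. Mao and A. Roth. Exponential separations in local differential privacy. *SODA*, 2020.

[16] S. Kasiviswanathan, H. Lee, K. Nissim, S. Raskhodnikova and A. Smith. What can we learn privately? *SIAM J. Comput.*, 2011.

[17] J. Mourtada and L. Rosasco. An elementary analysis of ridge regression with random design. *C. R. Math.*, 2022.

[18] O. Shamir, N. Srebro and T. Zhang. Communication-efficient distributed optimization using an approximate Newton-type method. *ICML*, 2014.

[19] A. Smith, A. Thakurta and J. Upadhyay. Is interaction necessary for distributed private learning? *IEEE Symposium on Security and Privacy*, 2017.

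[20] S. van de Geer, P. Bühlmann, Y. Ritov and R. Dezeure. On asymptotically optimal confidence regions and tests for high-dimensional models. *Ann. Statist.*, 2014.

[21] D. Wang and J. Xu. On sparse linear regression in the local differential privacy model. *ICML*, 2019.

[22] C.-H. Zhang and S. Zhang. Confidence intervals for low dimensional parameters in high dimensional linear models. *J. R. Stat. Soc. B*, 2014.

[23] Y. Zhang, J. Tuo, M. Ding, Y. Ma and D. Wang. On the limits of sparse linear model with shuffled differential privacy. arXiv:2610.32822, 2026.

[24] L. Zhu, M. Ding, V. Aggarwal, J. Xu and D. Wang. Improved analysis of sparse linear regression in local differential privacy model. *ICLR*, 2024.
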